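\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb,enumerate,fullpage,parskip}
\usepackage[colorlinks=true]{hyperref}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\cV}{\mathcal V}
\newcommand{\cK}{\mathcal K}
\newcommand{\cR}{\mathcal R}
\newcommand{\cP}{\mathcal P}
\newcommand{\cL}{\mathcal L}
\newcommand{\cE}{\mathcal E}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cM}{\mathcal M}
\newcommand{\haar}{\mathfrak m}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Fix}{Fix}
\DeclareMathOperator{\Hol}{Hol}
\DeclareMathOperator{\Jet}{Jet}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sr}{sr}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{theoremA}{Theorem}
\renewcommand{\thetheoremA}{\Alph{theoremA}}
\newtheorem{lemma}[theorem]{Lemma}
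\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem*{definitionN}{Definition}

\title[Smooth rigidity from coarse periodic data]{Smooth rigidity of codimension one Anosov diffeomorphisms from coarse periodic data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We ask how little periodic data forces a $C^0$ conjugacy between two smooth codimension one Anosov diffeomorphisms to be smooth. We show that three numbers suffice in every dimension: the two Jacobians and one measure of distortion. They need only agree up to a bounded factor, and only at a positive proportion of the periodic points. We assume no closeness to a linear map, and no bunching, domination or genericity. We also obtain an alternative in which the distortion is replaced by the spectral radius of a smooth linear cocycle.
\end{abstract}

\maketitle

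\section{Introduction}

A diffeomorphism $f$ of a closed connected $d$-manifold is \emph{Anosov} when the tangent bundle is the sum of two invariant subbundles $E^s$ and $E^u$, the first uniformly contracted and the second uniformly expanded. It has \emph{codimension one} when one of them is a line bundle, which is automatic for $d\le3$. By Franks and Newhouse \cite{Fr,Ne}, such a map is topologically conjugate to a hyperbolic toral automorphism.

The smooth classification is much finer. If a conjugacy $h$ from $f$ to $g$ is a $C^1$ diffeomorphism, then $D_pf^n$ and $D_{h(p)}g^n$ are conjugate whenever $f^n(p)=p$. The \emph{matching periodic data problem} asks for a converse. Our aim is to prove the converse from a small part of this data. For $p\in\Fix(f^n)$, let $r_1\ge\dots\ge r_d$ be the moduli of the eigenvalues of $D_pf^n$. The \emph{Jacobians} and the \emph{total distortion} at $p$ are
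\[
J^s=\prod_{r_i<1}r_i,\qquad J^u=\prod_{r_i>1}r_i,\qquad \Theta=\prod_{i<j}\frac{r_i}{r_j}.
\]

\begin{definitionN}
Positive functions $a_n$ on $\Fix(f^n)$ and $b_n$ on $\Fix(g^n)$ \emph{coarsely match} if, for some $C$,
\[
\limsup_{n\to\infty}\frac{\#\{p\in\Fix(f^n): C^{-1}\le a_n(p)/b_n(h(p))\le C\}}{\#\Fix(f^n)}>0 .
\]
\end{definitionN}

Earlier work on the problem assumes exact matching at every periodic point. On $\T^2$ it was settled by de la Llave, Marco and Moriy\'on \cite{dlL,MM}. When one of the maps is linear, it was solved locally on $\T^3$ in \cite{GG,KS09,Go} and globally by DeWitt and Gogolev \cite{DG}. Wang \cite{Wa} has now treated all irreducible automorphisms; see also \cite{KS26}.

Less is known for two non-linear maps. Gogolev and Guysinsky \cite{GG} obtained a $C^{1+\text{H\"older}}$ conjugacy near automorphisms of $\T^3$ with real spectrum. Gogolev and Rodriguez Hertz \cite{GRH} showed that the Jacobians suffice on open dense sets of maps near suitably bunched codimension one automorphisms. Most recently, Marshall Reber and Pavez-Molina \cite{MP} used the full periodic data to complete the picture near automorphisms of $\T^3$ with non-real eigenvalues. For $C^\infty$ maps, we remove the restrictions on the neighborhood, the spectrum and the dimension from their theorem, and we discard most of the data.

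\begin{theoremA}\label{thm:A}
Let $h$ be a homeomorphism conjugating two $C^\infty$ codimension one Anosov diffeomorphisms $f$ and $g$. If each of $J^s$, $J^u$ and $\Theta$ coarsely matches, then $h$ is a $C^\infty$ diffeomorphism.
\end{theoremA}

Thus, if $h$ is not smooth, one of the three numbers detects this at asymptotically almost every periodic point, with a discrepancy tending to infinity. The third number cannot be omitted \cite[Remarks after Theorem 1.1]{GRH}. The special case of exact matching answers, for pairs of Anosov diffeomorphisms, the question on $\T^3$ posed in \cite{MP}, as well as \cite[Problem 1.6]{GRH}. For real-valued cocycles, positive proportion hypotheses were studied by Dilsavor and Marshall Reber \cite{DM}.

Much of the proof does not use that the cocycle is a derivative, and it gives a non-commutative relative of \cite[Theorem 1.2]{GRH}. We write $\sr$ for the spectral radius.

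\begin{theoremA}\label{thm:B}
Let $f,g,h$ be as above, with $d\ge3$ and with coarsely matching Jacobians. Let $A$ and $A'$ be $C^\infty$ linear cocycles over $f$ and $g$ whose spectral radii coarsely match. Suppose that the top Lyapunov exponent $\chi$ of $A$ for the measure of maximal entropy is simple. Then either $h$ is a $C^\infty$ diffeomorphism, or the distributions of $\log\sr(A^n_p)-n\chi$ over $p\in\Fix(f^n)$ form a tight sequence.
\end{theoremA}

For example, a simple top exponent of $Df$ can take the place of $\Theta$ as soon as it fluctuates.

We use infinitely many derivatives, so we do not recover the finite regularity statements of \cite{MP}. Codimension one cannot simply be dropped, because of de la Llave's examples on $\T^4$ \cite{dlL}. Those examples have reducible linear part, and we leave the following open.

{\bf\noindent Question.} Do the Lyapunov exponents of periodic orbits determine every $C^\infty$ Anosov diffeomorphism of a torus with irreducible linear part?

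\subsection*{Organization of the paper}
Section \ref{sec:prelim} collects tools on foliations, normal forms and holonomies. In Section \ref{sec:rel} we study sections which are smooth for $f$ and for $g$ and satisfy a measurable linear relation. They generalize the matching functions of \cite{GRH}, where the foliation by common level sets also originates. We show that their jets are smooth along stable leaves. A degree count, Proposition \ref{prop:degree}, then takes the place of bunching.

Section \ref{sec:proof} proves Theorems \ref{thm:A} and \ref{thm:B} from a matching theorem and a linearization theorem, which are established in Sections \ref{sec:match} and \ref{sec:lin}. Our use of polynomial approximation and of Zariski closures in normal form coordinates is indebted to \cite{TZ,EPZ,BEFR}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Anosov diffeomorphisms}
Passing to inverses if necessary, we assume $\dim E^s=1$. Using $h$ and the bi-H\"older conjugacy of \cite{Fr,Ne}, we regard $f$, $g$ and a hyperbolic automorphism $L$ as one map of $\T^d$, smooth for three smooth structures. Unless we say otherwise, smoothness and distance refer to $f$. We write
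\[
\R^d=\E\oplus\R,\qquad L(v+t)=Lv+\nu t,\qquad W^u(z)=z+\E,\qquad W^s(z)=z+\R .
\]
The norm $|w|$ of $w\in\R^d$ is Euclidean. All metrics are adapted, and $\theta<1$ bounds all contraction rates.

Each rational factor of the characteristic polynomial of $L$ has a root in the unit disc, so $L$ is irreducible. Hence every nonzero invariant subspace acts ergodically by translations on $(\T^d,\haar)$, where $\haar$ is Haar measure. If $d\ge3$, the spectral radius $\lambda$ of $L$ satisfies
\begin{equation}\label{eq:gap}
\lambda|\nu|<1 .
\end{equation}

We use Markov partitions, equilibrium states \cite{Bo}, Oseledets' theorem and the Liv\v sic theorems freely, along with three other standard facts.
\begin{enumerate}[(F1)]
\item The bundle $E^u$ is $C^1$ \cite{HP}.
\item A conjugacy that preserves the one-dimensional stable Jacobians at all periodic points is uniformly $C^\infty$ along stable leaves \cite{dlL}.
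\item A function that is uniformly $C^\infty$ along stable and unstable leaves is $C^\infty$ \cite{Jo}.
\end{enumerate}

\begin{lemma}\label{lem:tight}
Let $\psi$ be a measurable real function on an ergodic finite extension $\hat L$ of $(L,\haar)$, with Birkhoff sums $\psi_n$. If the measure of $\{|\psi_n|\le C\}$ does not tend to zero, then $\psi$ is a measurable coboundary.
\end{lemma}

\begin{proof}
Let $U_\xi a=e^{i\xi\psi}a\circ\hat L$. Bounding the indicator of $[-C,C]$ by a Fej\'er kernel shows that $\langle U_\xi^n1,1\rangle\not\to0$ for a set of $\xi$ of positive measure. For such $\xi$, a subsequence of $U_\xi^n$ has a weak limit $V\neq0$. Mixing of $L$ gives $|\langle Va,b\rangle|\le C\|a\|_1\|b\|_1$, so $V$ has a bounded kernel and is compact. Since $U_\xi$ commutes with $V^*V$, it has an eigenfunction. Thus $e^{i\xi\psi}$ is cohomologous to a constant.

The $\xi$ with this last property form a group, which is therefore $\R$. By a theorem of Moore and Schmidt \cite{MS}, $\psi$ is then itself cohomologous to a constant. The hypothesis forces the constant to be zero.
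\end{proof}

Let $Q_n=(L^n-I)^{-1}[0,1)^d$. Each $L^jQ_n$ is a fundamental domain for the finite group $\Fix(L^n)$, and
\begin{equation}\label{eq:shadow}
|L^jw|\le C\theta^{\min(j,n-j)}\qquad(w\in Q_n,\ 0\le j\le n).
\end{equation}
So the $n$th Birkhoff sums of a H\"older function at $p$ and at $p+w$ differ by a bounded amount. By Lemma \ref{lem:tight} and Liv\v sic regularity, \emph{coarsely matching Jacobians agree at all periodic points}. With (F2) and (F3), this proves Theorem \ref{thm:A} for $d=2$.

From now on $d\ge3$ and the Jacobians agree. Let $\mu$ be the common SRB measure. Invariant objects are understood to be measurable and defined $\mu$-almost everywhere. A \emph{large set} has measure as close to one as we wish, and the finitely many measurable quantities in use are bounded and uniformly continuous on it. An invariant subbundle is \emph{$u$-smooth} if on almost every unstable leaf it agrees almost everywhere with a $C^\infty$ subbundle. We define \emph{$s$-smooth} likewise, and \emph{bi-smooth} means both. Two principles recur.

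\emph{Recurrence.} An invariant family of neighborhoods of $z$ in $W^s(z)$, or in $z+X$ with $X\subset\E$ invariant, almost surely consists of whole leaves. Indeed, the inner radius grows by a definite factor under $L^{-1}$ or $L$. Hence invariant bundle maps that are smooth along leaves have constant rank on almost every leaf. In particular, sums, intersections, images and kernels preserve $u$-smoothness and $s$-smoothness.

\emph{The Hopf argument.} Almost every pair of points on a leaf returns simultaneously to a given large set at arbitrarily small distances. So an invariant section of an isometric cocycle is preserved by any invariant transport along leaves that is close to the identity between nearby points of a large set.

\begin{lemma}\label{lem:criterion}
If $h$ restricts to a $C^\infty$ diffeomorphism on almost every unstable leaf, then $h$ is a $C^\infty$ diffeomorphism.
\end{lemma}

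\begin{proof}
Fix $r$ with $\theta^r\|Dg\|<1$, and let $M(z)$ be the $C^r$ norm of $h$ on the unit unstable ball at $z$. As $h$ is uniformly continuous, interpolation on small balls gives $|D^ih|\le\eps M(z)^{i/r}+C_\eps$ on the half ball, for $0<i<r$.

Differentiate $h=g^nhf^{-n}$ up to $r$ times. The term containing $D^rh$ is at most $C\theta^{rn}\|Dg\|^nM(z)$. The other terms involve products of lower derivatives of total order at most $r$. Choosing $n$ and then $\eps$, we get $M(f^nz)\le M(z)/2+C$. Hence $M\le2C$ almost everywhere. By Arzel\`a--Ascoli, $h$ is uniformly $C^\infty$ along all unstable leaves. Now apply (F2) and (F3), and argue in the same way for $h^{-1}$.
\end{proof}

\subsection{Regularity of foliations}
Write $D^uf=Df|_{E^u}$, and let $J^u_n,J^s_n$ be the Jacobians of $f^n$ on $E^u$ and on $T\T^d/E^u$. Let $\varphi$ be Lipschitz and uniformly $C^\infty$ along unstable leaves, as $\log J^u_1$ and $\log J^s_1$ are. Put
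\[
\Hol_t(y)=y+t,\qquad \sigma_t(y)=\sum_{n\ge0}\big[\varphi(f^n(y+t))-\varphi(f^ny)\big].
\]
On $W^u(z)$ we also have the smooth function $\rho(y)=\exp\sum_{n\ge1}[\varphi(f^{-n}y)-\varphi(f^{-n}z)]$, which depends on $z$ only through a constant factor. Stable holonomy need not be Lipschitz, but a volume estimate controls it on average; compare \cite{Zh}.

\begin{lemma}\label{lem:sobolev}
For small $\eps>0$, the function $\Sigma(y)=\sum_{n\ge0}\|D^u_yf^n\|J^s_n(y)^{1-\eps}$ has uniformly bounded integral on unit unstable balls. On every unstable leaf, $\Hol_t$ and $\sigma_t$ are locally $W^{1,1}$, uniformly for bounded $t$. If $\delta=\dist(y,y+t)$ is small, then almost everywhere
\[
|D_y\Hol_t-\mathrm{Id}|+|d_y\sigma_t|\le C\delta^{1-\eps}\Sigma(y).
\]
\end{lemma}

\begin{proof}
The integral of $J^u_nJ^s_n$ over the manifold is its volume. By bounded distortion along stable leaves and absolute continuity, the integrals over unit unstable balls are bounded too. Since $\dim E^u\ge2$, we have $\|D^uf^n\|\le C\theta^nJ^u_n$. The first claim follows.

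Let $\pi$ be the map between nearby unstable plaques that slides along a fixed smooth transverse line field, and let $\pi'=f^{-1}\pi f$. By (F1), between plaques at distance $\delta$ both maps are $O(\delta)$-close to the inclusion in $C^1$. The maps $H_n=f^{-n}\pi f^n$ converge uniformly to $\Hol_t$, and $H_{n+1}=f^{-n}\pi'f^n$. The maps $f^{-n}$ are uniformly $C^2$ on unstable leaves, so
\[
|D_yH_{n+1}-D_yH_n|\le C\delta J^s_n(y)\|D^u_yf^n\| .
\]
Summing proves the claims for $\Hol_t$.

The sums $\sum_{j<n}[\varphi f^jH_n-\varphi f^j]$ converge uniformly to $\sigma_t$. Their increments are
\[
(\Psi_n\pi'-\Psi_n\pi+\varphi\pi'-\varphi)\circ f^n,\qquad \Psi_n=\sum_{j=1}^n\varphi f^{-j},
\]
and the $\Psi_n$ have bounded first and second leafwise derivatives. By interpolation, $\varphi\pi'-\varphi$ is $O(\delta^{1-\eps})$ in $C^1$ between plaques at distance $\delta$. We conclude as before.
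\end{proof}

We call an invariant object \emph{almost Lipschitz} if, for every $\eps>0$, it is $(1-\eps)$-H\"older along local stable leaves on large sets.

\begin{proposition}\label{prop:foliation}
Let $F\subset E^u$ be invariant, $u$-smooth, integrable and almost Lipschitz. Then its leaves are the cosets of an $L$-invariant subspace $X\subset\E$. If $d\log\rho|_F$ is also almost Lipschitz, then on every unstable leaf the function
\[
\Delta(y)=\log\rho(y+t)-\log\rho(y)+\sigma_t(y)
\]
is constant along cosets of $X$, for every $t$.
\end{proposition}

\begin{proof}
For almost every pair of leaves and almost every $y$ in the first, $f^ny$ and $f^n(y+t)$ lie in a large set infinitely often. At these times, the identity $\Hol_t=f^{-n}\Hol_{\nu^nt}f^n$ and Lemma \ref{lem:sobolev} show that $D_y\Hol_t$ sends unit vectors of $F$ within $C\|D^u_yf^n\|J^s_n(y)^{1-\eps}$ of $F$. This tends to zero because $\Sigma(y)<\infty$. So a local first integral of $F$, composed with $\Hol_t$, is a continuous $W^{1,1}$ function with zero derivative along $F$. Hence $\Hol_t$ maps plaques of $F$ to plaques.

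Therefore almost all unstable leaves of $\R^d$ carry the same topological foliation of $\E$. It is invariant under the projection of $\Z^d$, which is dense in $\E$. A uniform limit of paths in leaves lies in a leaf, so the foliation is invariant under all translations. The leaf through $0$ is a path-connected subgroup, hence a subspace.

The form $d\Delta$ is equivariant, so the same bound applies to $d\Delta|_F$. This proves the second claim for almost every pair of leaves, and then for all pairs by continuity.
\end{proof}

\subsection{Normal forms}
Let $\cV$ be a continuous linear cocycle over $f$ that is uniformly $C^\infty$ along unstable leaves. We denote by $\Jet^r\cV$ the cocycle of $r$-jets of sections along these leaves, and by $\|\cdot\|_l$ the $C^l$ norm on a fixed small unstable ball about the current point of the orbit. All leafwise derivatives of $f^{-n}$ are $O(\theta^n)$, so the chain rule gives
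\begin{equation}\label{eq:push}
\|f^n_*\Phi\|_l\le C_le^{\kappa n}\|\Phi\|_l,\qquad
\|f^n_*\Phi\|_l\le C_le^{\kappa n}\theta^{rn}\|\Phi\|_l\quad\text{if }j^r_z\Phi=0,\ l>r .
\end{equation}
Here $\kappa$ does not depend on $l$ or $r$.

A smooth section $P$ over $W^u(z)$ is \emph{polynomial of weight at most $k$} if $\limsup\frac1n\log\|f^{-n}_*P\|_l\le k$ for all $l$. The space $\cP^k_z$ of these sections depends only on the leaf. The following is a linear version of the normal forms of \cite{GK,KS17}.

\begin{proposition}\label{prop:normal}
Given $k$, the following hold for all large $r$ and almost every $z$.
\begin{enumerate}[(a)]
\item The map $j^r_z$ is an isomorphism from $\cP^k_z$ onto the sum of the Oseledets spaces of $\Jet^r\cV$ with exponents at least $-k$.
\item For every smooth $\Phi$ there is $P\in\cP^k_z$ with $\|f^n_*(\Phi-P)\|_{r+1}\le C(z)e^{-kn}\|\Phi\|_{r+1}$ for all $n\ge0$.
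\item Let $U\subset\cV$ be invariant and $u$-smooth. If $P\in\cP^k_z$ has the $r$-jet at $z$ of a section of $U$, then $P$ is a section of $U$.
\end{enumerate}
In particular, every such $U$ is spanned by polynomial sections. Moreover, there are coordinates and a frame near $z$ in which the polynomial sections are those with polynomial coefficients.
\end{proposition}

\begin{proof}
Take $r$ with $e^\kappa\theta^r<e^{-|k|-1}$. If $j^r_zP=0$, then \eqref{eq:push} applied to $f^{-n}_*P$ gives $P=0$. Jets of elements of $\cP^k_z$ clearly lie in the stated sum. Conversely, let $a$ lie in this sum, and let $\Psi_n$ be the Taylor polynomial of $f^{-n}_*a$ in a chart. Since $f_*\Psi_{n+1}-\Psi_n$ has zero $r$-jet, \eqref{eq:push} shows that $f^n_*\Psi_n$ converges to an element of $\cP^k_z$. This proves (a).

For (b), choose $P$ so that $j^r_z(\Phi-P)$ has exponent less than $-k$, and telescope in the same way with the Taylor polynomials of $f^j_*(\Phi-P)$.

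For (c), take $n$ with $f^{-n}z$ in a large set. The component of $f^{-n}_*P$ normal to $U$ has zero $r$-jet, so it is $O(e^{(k+1)n}\theta^{rn})$ on the preimage of the ball at $z$. Push forward and let $n\to\infty$.

Finally, lift Oseledets bases of $(E^u_z)^*$ and $\cV_z$ to polynomial functions $x_i$ vanishing at $z$ and to polynomial sections $e_j$, of the corresponding weights. The sections $x^\alpha e_j$ are independent, and by the dimension count in (a) they span.
\end{proof}

For a $C^\infty$ cocycle, the same construction for $f^{-1}$ gives \emph{$s$-polynomial} sections along stable leaves.

\subsection{Holonomies and linear cocycles}
Let $U_1\subset U_2$ be invariant and $u$-smooth, and suppose that $U=U_2/U_1$ has a single exponent $\chi$. Jets of sections of $U$ with zero value have exponents less than $\chi$. By Proposition \ref{prop:normal}, each vector of $U$ therefore extends uniquely to the class of a polynomial section of $U_2$ of weight at most $-\chi$. We call these classes \emph{$u$-parallel}; they define the \emph{unstable holonomy} of $U$. Stable holonomy is defined in the same way.

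\begin{proposition}\label{prop:ledrappier}
Every invariant subbundle of $U$ is $u$-parallel. There is an invariant finite family of nonzero subspaces $W_j\subset U$ equipped with conformal structures, and it is $u$-parallel. The same family is $s$-parallel if $U$ also has a stable holonomy as above.
\end{proposition}

\begin{proof}
We use Ledrappier's invariance principle \cite{Le}; see also \cite{AV}. It concerns a log-integrable matrix cocycle with a single exponent, measurable for a decreasing generating $\sigma$-algebra. It states that every invariant family of probability measures on projective space is measurable for that $\sigma$-algebra.

Identify the fibers of $U$ over each unstable Markov plaque by holonomy, and use the supremum norm over the plaque. The resulting cocycle is bounded above. Its log-determinant is bounded above and cohomologous to a bounded function, hence integrable. So the inverse cocycle is log-integrable, and it depends only on the plaque. The principle now shows that invariant families of measures on the projectivization of $U$, or of an exterior power, are parallel. Dirac measures give the first claim.

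An invariant family of measures on $\mathbb PU$ exists by averaging. Among the subspaces of least dimension that have positive mass, let the $W_j$ be those of greatest mass. The restriction of the measure to $\mathbb PW_j$ gives no mass to proper subspaces. It thus determines a conformal structure, namely the unique minimizer of $\int\log (q(w,w)/|w|^2)$ among scalar products $q$ of determinant one.
\end{proof}

For a $C^\infty$ cocycle, the top Oseledets bundle $B$ is $u$-smooth and the sum $B^-$ of the other Oseledets bundles is $s$-smooth, by Proposition \ref{prop:normal}. So $B\cong\cV/B^-$ has both holonomies. A \emph{top line} of $\cV$ is an invariantly oriented line bundle $B_2/B_1$, where $B_1\subset B_2\subset B$ are invariant. A line cocycle is \emph{constant} if it is measurably cohomologous to a constant.

Consider an oriented line cocycle over $(L,\haar)$ with both holonomies, lifted to $\R^d$. Choose measurably a positive parallel section $e_t$ on each unstable leaf, and a positive parallel section $b_v$ of the dual on each stable leaf. Its \emph{kernel} is
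\[
\phi(v+t)=\langle b_v,e_t\rangle(v+t).
\]
Up to factors depending only on $v$ or only on $t$, it is well defined and invariant under $\Z^d$ and $L$. Its cross ratios are the periodic cycle functionals of \cite{KK}.

\begin{lemma}\label{lem:rank}
Let $0\ne X\subset\E$ be invariant. Suppose that, for almost every $z$, the functions $t\mapsto\phi(z+v+t)$ lie in one finite dimensional space for almost every $v\in X$. Then the cocycle is constant.
\end{lemma}

\begin{proof}
The dimension $m$ of the smallest such space is constant, by ergodicity of $X$. A basis defines a measurable curve $c_z:\R\to\mathbb P^{m-1}$, not essentially contained in a hyperplane. Its class modulo $\mathrm{PGL}_m$ depends only on $z\in\T^d$ and is $X$-invariant.

Consider the set of $(t_1,\dots,t_m)$ for which the $c_z(t_i)$ are dependent. By ergodicity it is essentially independent of $z$. So it is invariant under diagonal translations and under multiplication by $\nu$. If $c_z$ sent a set of positive measure into a hyperplane, then zooming in at a density point would make almost all tuples dependent, which is impossible. Hence almost every $(m+1)$-tuple gives a projective frame.

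The coordinates of $c_z(t)$ in such a frame are again independent of $z$. So almost all $c_z$ are projectively equivalent to one curve $c$, and translations of $t$ act on $c$ through a measurable homomorphism $\R\to\mathrm{PGL}_m$. Thus $c(t)=e^{tN}c_0$ with $N$ traceless. Invariance under $L$ makes $N$ conjugate to $\nu N$, so $N$ is nilpotent.

Our space therefore consists of all products $\beta(t)p(t)$ with $\deg p<m$, for a function $\beta$ that is unique up to a constant. Write $\phi(z+t)=\beta(t)p_z(t)$. The complex roots of $p_z$ are almost surely nonzero, and they are multiplied by $\nu$ when $z$ is replaced by $Lz$. By Poincar\'e recurrence there are none. Hence $m=1$.

Now let
\[
\Delta_z(v,t)=\log\frac{\phi(z+v+t)\phi(z)}{\phi(z+v)\phi(z+t)},\qquad v\in\E .
\]
It vanishes for $v\in X$. For $x\in X$ we get $\Delta_{z+x}(v,t)-\Delta_z(v,t)=\Delta_{z+v}(x,t)-\Delta_z(x,t)=0$. So $\Delta_z$ does not depend on $z$. It is then an $L$-invariant bilinear form, and vanishes by \eqref{eq:gap}. Thus there is a positive section over $\R^d$ parallel for both holonomies, unique up to a constant. The lattice multiplies it by an $L$-invariant homomorphism $\Z^d\to\R_+$, which is trivial, and $L$ multiplies it by a constant.
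\end{proof}

\section{Linear relations and regularity}\label{sec:rel}

Let $\cV=\cV^f\oplus\cV^g$ be the sum of a cocycle over $f$ and one over $g$, possibly zero. A section $(P,Q)$ is smooth, or polynomial, when each component is so for its own structure, and jets are taken componentwise. A \emph{relation} is an invariant subbundle $\mathcal S\subset\cV$, and its \emph{solutions} are the sections lying in $\mathcal S$ almost everywhere. We write $T$ for the orthogonal projection to $\mathcal S^\perp$, and we put
\[
\cK_z=\{\text{polynomial solutions over }W^u(z)\},\qquad \cR^m_z=j^m_z\cK_z .
\]
Let $\xi(z)$ be the unstable plaque of a fine Markov partition, with its conditional measure, and let $\xi_n(z)=f^{-n}\xi(f^nz)$.

\begin{lemma}\label{lem:zeroone}
Consider an invariant family of finite dimensional spaces of measurable sections over unstable leaves. On almost every leaf, each nonzero element is nonzero almost everywhere.
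\end{lemma}

\begin{proof}
The dimension of the subspace vanishing on $\xi(z)$ does not decrease along orbits, so it is constant. The sets $f^n\xi(f^{-n}z)$ exhaust the leaf, so this dimension is zero. By compactness, every nonzero element is nonzero on a proportion $c(z)>0$ of $\xi(z)$. If an element vanishes on a set of positive measure, martingale convergence gives a typical $y$ for which it vanishes on a proportion $1-o(1)$ of $\xi_n(y)$. As $c(f^ny)\not\to0$, the element is zero.
\end{proof}

The next estimate says that approximate solutions have jets close to those of exact solutions.

\begin{lemma}\label{lem:approx}
Given $m$, there is $\kappa$ with the following property. For every $K$ there is $r$ such that, for suitable large sets $G$ and constants $c,C>0$,
\begin{equation}\label{eq:approx}
\dist(j^m_z\Phi,\cR^m_z)\le Ce^{\kappa n}\big(\|T\Phi\|_{L^2(A)}+e^{-Kn}\|\Phi\|_r\big)
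\end{equation}
whenever $z,f^nz\in G$ and $A$ fills a proportion at least $1-c$ of $\xi_n(z)$. In particular, at almost every $z$ the jets of smooth local solutions lie in $\cR^m_z$.
\end{lemma}

\begin{proof}
Choose $P$ by Proposition \ref{prop:normal}(b) with $k=K$. By Lemma \ref{lem:zeroone} and compactness, at points $y\in G$ the distance from $P'\in\cP^K_y$ to $\cP^K_y\cap\cK_y$ is at most $C\|TP'\|_{L^2(A')}$, for every $A'$ filling a proportion $1-c$ of $\xi(y)$. Apply this to $f^n_*P$ and $f^nA$. Since $\mathcal S$ is invariant and $\xi_n(z)$ has measure at least $e^{-\kappa n}$, we get
\[
\dist(j^mf^n_*\Phi,\cR^m_{f^nz})\le C\big(e^{2\kappa n}\|T\Phi\|_{L^2(A)}+e^{-Kn}\|\Phi\|_r\big).
\]
Pulling back costs an exponential factor that depends only on $m$. Enlarge $\kappa$ accordingly. The last claim follows by taking $K>\kappa$ and $n\to\infty$.
\end{proof}

\subsection{The matching foliation}
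Let $\cM_z$ be the algebra of functions on $W^u(z)$ that are polynomial for both $f$ and $g$. It is the solution space of the relation $P=Q$.

\begin{proposition}\label{prop:X}
The common kernel $F$ of the differentials of elements of $\cM$ is tangent to the cosets of an invariant subspace $X\subset\E$. If $X=0$, then $h$ is a $C^\infty$ diffeomorphism. If $X\ne0$, then both Jacobians of $f$ and $g$ are cohomologous to those of $L$.
\end{proposition}

\begin{proof}
By recurrence $F$ is $u$-smooth, and it is integrable by definition. Let $\varphi^f$ and $\varphi^g$ be the logarithms of either Jacobian, and write $\varphi^f-\varphi^g=u\circ L-u$. By (F2), $u$ is Lipschitz along stable leaves. Consider the relation $P=e^uQ$ between the line cocycles $e^{\varphi^f}$ and $e^{\varphi^g}$. Its smooth solutions are those for which $P/\rho$ is smooth in both structures, where $\rho$ is built from $\varphi^f$. By Lemma \ref{lem:approx}, the first projection of $\cR^1$ is
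\begin{equation}\label{eq:onejet}
\{(a,\beta)\in\R\oplus(E^u)^*:\beta|_F=a\,d\log\rho|_F\}.
\end{equation}

Let $z$ and $z+t$ be points of a large set at distance $\delta$. Take a bounded solution at $z+t$, and move its two components to $W^u(z)$ by the smooth sliding maps of the two structures. The result $\Phi$ has $\|\Phi\|_r\le C$ and $|T\Phi|\le C\delta$. By Birkhoff's theorem, on a large set and for small $\delta$ there is a return time $n$ to $G$ with $1\le Kn/|\log\delta|\le2$. Then \eqref{eq:approx} gives the bound $C\delta^{1-2\kappa/K}$. As $K$ is arbitrary, \eqref{eq:onejet} is almost Lipschitz, and both parts of Proposition \ref{prop:foliation} apply.

If $X=0$, the common level sets of $\cM$ are discrete. The rank of $\cM$ is constant in each structure, so it is full in both, and Lemma \ref{lem:criterion} applies.

If $X\ne0$, Proposition \ref{prop:foliation} says that the kernel of $e^{\varphi^f}$ has rank one along $X$. By Lemma \ref{lem:rank} and Liv\v sic regularity, $\varphi^f$ is cohomologous to a constant. The constant is that of $L$, because $-\log J^u_1$ and $\log J^s_1$ have zero pressure.
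\end{proof}

\emph{For the rest of the paper we assume $X\ne0$.} Then $\mu=\haar$. By (F2) and (F3), the linear coordinate $t$ is a smooth submersion for both $f$ and $g$, and the curves $t\mapsto z+t$ are uniformly smooth. Thus $E^u$ is a smooth bundle, and so are the jet bundles of $C^\infty$ cocycles. All ambient cocycles are $C^\infty$ from now on, and all charts have $t$ as their last coordinate.

\subsection{Regularity along stable leaves}

\begin{proposition}\label{prop:smooth}
If a relation is $s$-smooth, then every $\cR^m$ is $s$-smooth.
\end{proposition}

\begin{proof}
Let $p$ be the rank of $\cR^m$ and let $\omega$ be a unit Pl\"ucker vector. Along $W^s(z)$, choose finitely many $s$-polynomial sections $b_i$ spanning the dual of $\bigwedge^p\Jet^m\cV$. It suffices to show that
\[
\Omega(t)=\big(\langle b_i,\omega\rangle\langle b_j,\omega\rangle\big)_{ij}(z+t)
\]
is projectively a polynomial curve for almost every $|t|\le1$. After common factors are removed, such a curve determines a smooth curve of subspaces.

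Choose $K$ large, then $l$ large, and then $G$ and $c$ as in Lemma \ref{lem:approx}. For $i=1,2$, let $A_i$ be the set of $y$ such that $T$ has $C^{l+1}$ norm at most $C$ on $y+[-i,i]$. Let $G_n$ be the set of $y\in G\cap f^{-n}G$ for which $A_2$ fills a proportion at least $1-c$ of $\xi_n(y)$. Given $\eta>0$, we can arrange that $\mu(G_n)\ge1-\eta$ for all $n$.

Put $y=f^nz$. Consider the sections which, in fixed charts and frames near $y$, are polynomials of degree at most $l$ in the leafwise coordinates. On this finite dimensional space define the quadratic forms
\[
q_\tau(\Phi)=|\Phi|^2+e^{2Kn}\int_{\{v\,:\,|L^nv|\le1,\ y+v\in A_1\}}|T\Phi(y+v+\tau)|^2\,dv,\qquad|\tau|\le|\nu|^n .
\]
Suppose that $y+\tau\in G_n$, and let $j_\tau$ be the $m$-jet map at $y+\tau$. The ellipsoid $j_\tau\{q_\tau\le1\}$ is bounded, and by \eqref{eq:approx} it lies within $Ce^{(\kappa-K)n}$ of $\cR^m$. It contains a fixed ball in $\cR^m$, since the Taylor polynomial of a bounded solution has error $O(\theta^{ln})$ on the domain of integration. Therefore
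\[
\textstyle\bigwedge^p(j_\tau q_\tau^{-1}j_\tau^*)=c_\tau\,\omega\otimes\omega+O(e^{(\kappa-K)n}),\qquad C^{-1}\le c_\tau\le C .
\]

Pair both sides with $f^n_*b_i\otimes f^n_*b_j$ at $\tau=\nu^nt$. This loses an exponential factor independent of $K$. So for large $K$ the result is projectively $o(1)$-close to $\Omega(t)$. Now replace $q_\tau$, $j_\tau$ and $f^n_*b_i$ by their Taylor polynomials of degree $l$ in $\tau$. Since $q_\tau\ge|\cdot|^2$, the additional error is negligible for large $l$. We obtain polynomial curves, of degree independent of $n$, that are projectively $o(1)$-close to $\Omega$ on
\[
I_n=\{|t|\le1:f^n(z+t)\in G_n\}.
\]

For $z$ outside a set of measure $\sqrt\eta$, infinitely many $I_n$ have relative measure at least $1-\sqrt\eta$. Normalize the polynomial matrices and pass to a limit. Then $\Omega$ is projectively polynomial on a set of that relative measure. Two polynomial curves that agree on a set of positive measure are equal, so we may let $\eta\to0$.
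\end{proof}

\subsection{A degree estimate}
Smoothness along almost every leaf does not by itself control holonomy around a quadrilateral, whose interior meets exceptional leaves. The next result does. The idea is that transport over distance $\lambda^n$ has degree about $\lambda^n$ in $t$. By \eqref{eq:gap}, this is too small for it to vary on the scale $|\nu|^n$.

Let $Y\subset\E$ be an invariant subspace whose cosets form a smooth foliation of almost every unstable leaf. Let $N$ be a bi-smooth subbundle of a cocycle $\cV$ over $f$. Let $\cK$ now be any invariant family of spaces of smooth sections of $\cV$ over unstable leaves, with jets $\cR^r$. Denote by $\cJ^r_z$ the $r$-jets at $z$ of the sections that lie in $N$ along $z+Y$. We say that $(\cK,N)$ has \emph{finite type along $Y$} if all $\cR^r$ and $\cJ^r$ are bi-smooth and, for some $m$ and almost every $z$,
\begin{equation}\label{eq:type}
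P\in\cK_z,\quad j^m_zP\in\cJ^m_z\quad\Longrightarrow\quad P\in N\text{ along }z+Y .
\end{equation}

\begin{proposition}\label{prop:degree}
Suppose that $(\cK,N)$ has finite type along $Y$. For every $k$ there is $q$ such that the following holds for each $v\in Y$ and almost every $z$. Let $a$ and $b$ be $s$-polynomial sections, of weight at most $k$, of $\cR^m$ over $W^s(z)$ and of $N^\perp\subset\cV^*$ over $W^s(z+v)$. Let $P_t\in\cK_{z+t}$ have $m$-jet $a$ at $z+t$. Then
\[
\psi(t)=\langle b,P_t\rangle(z+v+t)
\]
agrees almost everywhere with a polynomial of degree at most $q$.
\end{proposition}

\begin{proof}
Let $\cE$ be the orthogonal complement of $\cR^m\cap\cJ^m$ in $\cR^m$. Let $\mathcal W$ be the quotient of $\cK_z$ by the sections lying in $N$ along $z+Y$. Taking the jet at $y\in z+Y$ and projecting maps $\mathcal W$ onto $\cE_y$. By \eqref{eq:type} and constant rank, this map is bijective. We get transport maps $H(y,y'):\cE_y\to\cE_{y'}$, which we extend by zero on $\cE_y^\perp$. Viewing $b$ as a functional on jets, we have $\psi(t)=\langle b,H(z+t,z+v+t)a\rangle$.

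Fix $\eps>0$ with $\lambda|\nu|e^{4\eps}<1$, and a large integer $r$ to be chosen below. Let $G$ be a large set such that, for $z\in G$, all these objects up to order $r$ are uniformly smooth and nondegenerate near the segment $z+[0,1]v$. Below, $\kappa$ may grow from line to line, but \emph{it never depends on $r$ or $G$}.

Take a stable segment $y+[0,1]$, with the unit of $t$ so small that such segments fit in charts. Put $I=\{t\in[0,1]:f^{-n}(y+t)\in G\}$. Divide the segment from $y$ to $y+L^nv$ by points $y_0,\dots,y_J$ with spacing at most $e^{-\eps n}$ and $J\le C\lambda^ne^{\eps n}$. The pieces, and their stable translates, have Riemannian diameter at most $\delta=Ce^{-\alpha\eps n}$, where $\alpha$ is a H\"older exponent. Write $H_j(t)=H(y_j+t,y_{j+1}+t)$. For $t\in I$, pulling back by $f^n$ shows that
\begin{equation}\label{eq:partial}
\|H_j(t)\cdots H_i(t)\|\le Ce^{\kappa n}\qquad(i\le j).
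\end{equation}

\emph{Step 1: a formula for one transport.} Define $\tilde H_j(t)$ as follows. Project a jet to $\cE$ and take its lift of least norm to $\cR^r$. Form the Taylor polynomial $\tilde P$ of this lift. Then take the $m$-jet of $\tilde P$ at $y_{j+1}+t$ and project to $\cE$. We claim that
\begin{equation}\label{eq:onestep}
\|H_j(t)-\tilde H_j(t)\|\le Ce^{\kappa n}\delta^{r-m}\qquad(t\in I).
\end{equation}

The lift of a unit jet has norm at most $Ce^{\kappa n}$. Indeed, we may pull the jet back, extend it to an element of $\cK$, and push forward using \eqref{eq:push}. Let $\beta$ be the push-forward by $f^n$ of the orthogonal projection with kernel $\cR^{m+1}$. By \eqref{eq:push}, its $C^r$ norm is at most $Ce^{\kappa n}$. The section $\beta(j^{m+1}\tilde P)$ has zero $(r-m-1)$-jet at $y_j+t$. So it is $O(e^{\kappa n}\delta^{r-m})$ on the ball of radius $2\delta$. On the preimage of this ball, $j^{m+1}f^{-n}_*\tilde P$ is therefore within $Ce^{\kappa n}\delta^{r-m}$ of $\cR^{m+1}$.

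Along the pulled back $Y$-leaf, project $j^mf^{-n}_*\tilde P$ to $\cE\cong\mathcal W$. The derivative of this $\mathcal W$-valued function is a bounded linear function of the $(m+1)$-jet, and it vanishes on $\cR^{m+1}$. Integrate it along a broken geodesic in the $Y$-leaf that follows our piece of segment and stays in the preimage of the ball. By H\"older continuity there is such a path of length at most $Ce^{\kappa n}$. Pushing forward gives \eqref{eq:onestep}.

\emph{Step 2: rational approximation.} Let $U$ be one of $\cR^r$, $\cR^m$ and $\cR^m\cap\cJ^m$. We claim that, for every $K$, the projector onto $U(y_j+t)$ is approximated for almost all $t\in I$, within $Ce^{-Kn}$, by a rational function of $t$ of degree at most $Ce^{\eps n}$.

Fix a long typical stable segment whose middle part meets every unit unstable ball, and a smooth nonvanishing Pl\"ucker section of $U$ over it. Its preimage under $f^l$ contains a segment $y'+[0,1]$ with $y'-y_j\in\E$ and $|y'-y_j|\le C\theta^l$. For $t\in I$, the bundle $U$ is Lipschitz along the unstable leaf near $y_j+t$, with a constant exponential in $n$. Taking $l$ to be a large multiple of $n$, we may therefore replace $y_j$ by $y'$.

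Over $y'+[0,1]$, the pulled back Pl\"ucker section has norm at least $C^{-1}e^{-\kappa'n}$. By \eqref{eq:push} for $f^{-1}$, its $C^i$ norm is at most $C_ie^{\kappa'n}$, with $\kappa'$ independent of $i$. Jackson's theorem approximates it by a polynomial of degree at most $e^{\eps n}$ with error $C_ie^{(\kappa'-i\eps)n}$. The projector is rational in this section and the metric. The metric and the chart data are uniformly smooth in $t$ and can be approximated in the same way. Taking $i$ large proves the claim.

Let $\Pi_r,\Pi_m$ be the projectors onto $\cR^r,\cR^m$, and let $p$ be truncation of jets. The least lift is
\[
\Pi_rp^*(p\Pi_rp^*+1-\Pi_m)^{-1},
\]
and the inverse here has norm at most $Ce^{\kappa n}$. So $\tilde H_j$ has rational approximations of the same kind. Given $K$, choose $r$ large in \eqref{eq:onestep} and multiply the $J$ approximations. By \eqref{eq:partial}, errors of size $\eta$ in the factors give a total error of at most $Ce^{\kappa n}((1+Ce^{\kappa n}\eta)^J-1)$. We obtain a rational matrix $R$ of degree $D\le C\lambda^ne^{2\eps n}$ such that
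\[
\|H(y+t,y+L^nv+t)-R(t)\|\le Ce^{-Kn}\quad\text{for almost all }t\in I .
\]

\emph{Step 3: conclusion.} Let $w_i$ be the zeros and poles of the nonzero entries of $R$, with multiplicity. Given $\eta>0$, remove neighborhoods of the $w_i$ of total length $\eta/2$ and apply Markov's inequality. For $t_0\in[0,1]$ outside a set of measure $\eta$ we get
\[
\sum_i|t_0-w_i|^{-1}\le C_\eta D\log D .
\]
If also $t_0\in I$, then $\|R\|\le Ce^{\kappa n}$ on the complex disc of radius $(2C_\eta D\log D)^{-1}$ about $t_0$. For large $n$ this radius exceeds $e^{\eps n}|\nu|^n$.

Fix $t_1>0$. By Cauchy's estimates, on $|t-t_0|\le t_1|\nu|^n$ the matrix $R$ is within $Ce^{-Kn}$ of a polynomial whose degree depends only on $K$, $\kappa$ and $\eps$. For $z=f^{-n}(y+t_0)$, the same holds for $f^n_*a$ and $f^n_*b$, by the definition of polynomial sections. Take $K$ large in terms of $k$ and $\kappa$. By invariance, $\psi$ is then within $Ce^{-n}$ of a polynomial of a fixed degree $q$ on the set $\{|t|\le t_1:z+t\in G\}$.

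By Fubini, for each large $n$ this holds on a set of $z$ of measure at least $\mu(G)-2\eta$. So it holds for infinitely many $n$ on a set of that measure. For such $z$, the function $\psi$ is a polynomial of degree at most $q$ on $\{|t|\le t_1:z+t\in G\}$. Let $\mu(G)\to1$, $\eta\to0$ and $t_1\to\infty$.
\end{proof}

\section{Proof of Theorems \ref{thm:A} and \ref{thm:B}}\label{sec:proof}

By Proposition \ref{prop:X}, both theorems hold when $X=0$, so we keep the assumption $X\ne0$. We use two results whose proofs we postpone. Put
\[
\mathcal T^f=\bigotimes_{k=1}^{d-1}{\textstyle\bigwedge^k}E^u,
\]
and define $\mathcal T^g$ in the same way.

\begin{theorem}[Matching theorem]\label{thm:match}
If a top line of a cocycle over $f$ is measurably isomorphic to a top line of a cocycle over $g$, then both are constant.
\end{theorem}

\begin{theorem}[Linearization theorem]\label{thm:lin}
If a positive tensor power of $\mathcal T^f$ has a constant top line, then the smooth structure of $f$ agrees with the linear one on almost every unstable leaf.
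\end{theorem}

The periodic data enter through the following proposition. The top exponents need not be simple here.

\begin{proposition}\label{prop:periodic}
If the spectral radii of cocycles $A$ over $f$ and $A'$ over $g$ coarsely match, then positive tensor powers of $A$ and $A'$ have isomorphic top lines.
\end{proposition}

\begin{proof}
Let $B$ be the top Oseledets bundle of $A$, with exponent $\chi$. Choose a maximal flag of invariant subbundles of $B$. By Proposition \ref{prop:ledrappier}, each quotient $U$ is spanned by a finite family of subspaces $W_j$ with conformal structures, and all of this is parallel. Choose metrics $q_j\in\operatorname{Sym}^2W_j$ on the duals in these conformal classes, and let $c_j$ be the factor by which $A$ expands $W_j$. For a nonempty set $I$ of subspaces from one quotient, put
\[
\psi(z,I)=\frac1{|I|}\sum_{j\in I}\log c_j(z).
\]
This is a function on a finite extension of $L$.

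Choose $p\in\Fix(L^n)$ and $w,w'\in Q_n$ uniformly and independently. Let $k=\lfloor n/4\rfloor$, and put
\[
z=p+w,\qquad z'=p+L^{2k}w' .
\]
Both points have law $\haar$. We claim that for each $\eta>0$ there is $C$ such that, for large $n$ and with probability at least $1-\eta$,
\begin{equation}\label{eq:radius}
|\log\sr(A^n_p)-\psi_n(z,I)|\le C\quad\text{for some }I .
\end{equation}

Embed the bundle in a trivial one. Oseledets subspaces are H\"older continuous on large sets \cite{ABF}. So there is a large set $G$ such that the holonomy of $B$ along a leg of bounded length $\ell$ with ends in $G$ is bounded, with bounded inverse, and is $O(\ell^\alpha)$-close to the inclusion. By the maximal inequality, there is a large set $G'\subset G$ such that $G$ fills $99\%$ of every stable interval centered in $G'$.

Suppose that $x$, $x+u$ and their images under $L^k$ lie in $G'$, where $u\in\R^d$. Then $x$ and $x+u$ can be joined by a stable, an unstable and a stable leg, of lengths $O(|u|)$, whose corners lie in $G\cap L^{-k}G$. Indeed, more than half of the choices of a first leg of length at most $2|u|$ will do.

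With high probability, we can join $L^{n-k}z$ to $L^{-k}z'$, and $z'$ to $z$, in this way. Let $H_1,H_2$ be the holonomies along these two paths, and $H_1',H_2'$ those along their images under $L^k$. By \eqref{eq:shadow}, all four are bounded, while $H_1$ and $H_2'$ are exponentially close to inclusions. Put
\[
M=H_2'\,A^{2k}_{L^{-k}z'}\,H_1\,A^{n-2k}_{L^kz}\quad\text{on }B_{L^kz},
\]
and extend $M$ by zero on $B^-$.

The point $L^jp$ is $O(\theta^k)$-close to $L^jz$ for $k\le j\le n-k$, and to $L^jz'$ for $|j|\le k$. For any $\eps>0$, with high probability every product of length $j$ along these two segments has norm at most $e^{\chi j+\eps n}$, and the full products are exponentially smaller on $B^-$. Expanding the product along the orbit of $p$ gives
\[
\|A^n_{L^kp}-M\|\le e^{(\chi-c)n}
\]
for a fixed $c>0$. Also $e^{(\chi-\eps)n}\le\sr(M)\le\|M\|\le e^{(\chi+3\eps)n}$, where the lower bound comes from the determinant on $B$. Eigenvalues depend H\"older continuously on the matrix. Hence, for small $\eps$, the ratio $\sr(A^n_p)/\sr(M)$ tends to one.

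By equivariance, $M|_B$ is conjugate to $H_2H_1'A^n_z|_B$. This map preserves the flag and permutes the $W_j$ conformally. Its spectral radius is attained on one cycle $I$ of the permutation, which proves \eqref{eq:radius}.

Do the same for $A'$, obtaining $\psi'$. By hypothesis, the sums of $\psi-\psi'$ satisfy the assumption of Lemma \ref{lem:tight} on some ergodic component $\Omega$ of the finite extension formed by the triples $(z,I,I')$. So $\psi-\psi'$ is a coboundary on $\Omega$. The symmetric products
\[
\prod_{(I,I')\in\Omega_z}\ \prod_{j\in I}q_j^{|I'|}\qquad\text{and}\qquad
\prod_{(I,I')\in\Omega_z}\ \prod_{j\in I'}(q'_j)^{|I|}
\]
span top lines of tensor powers of $A$ and $A'$. The logarithms of their multipliers are $2|I||I'|$ times the sums of $\psi$ and of $\psi'$ over $\Omega_z$. These are cohomologous.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}]
At a periodic point, the spectral radius of $\mathcal T^f$ is $\prod_ir_i^{d-i}$, whose square is $\Theta\,(J^sJ^u)^{d-1}$. The Jacobians agree exactly, so the spectral radii of $\mathcal T^f$ and $\mathcal T^g$ coarsely match. By Proposition \ref{prop:periodic} and Theorem \ref{thm:match}, tensor powers of both have constant top lines. Theorem \ref{thm:lin} applies to $f$ and to $g$, and Lemma \ref{lem:criterion} finishes the proof.
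\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}]
In the same way, a tensor power of $A$ has a constant top line. Since $\chi$ is simple, this line is a power of $B$. So the function $\psi$ above is cohomologous to $\chi$, and \eqref{eq:radius} gives tightness.
\end{proof}

\section{The matching theorem}\label{sec:match}

Let $\cL=B_2/B_1$ be the top line of $\cV^f$, and put $S_i=B_i\oplus B^-$. Define $S_i'\subset\cV^g$ in the same way. These bundles are $s$-smooth by Proposition \ref{prop:ledrappier}. By the Hopf argument, the isomorphism $S_2/S_1\cong S_2'/S_1'$ is parallel for both holonomies. Hence
\[
\mathcal S=\{(P,Q)\in S_2\oplus S_2':[P]=[Q]\}
\]
is an $s$-smooth relation. Let $\cK$ consist of the first components of its polynomial solutions. It contains the $u$-parallel sections of $B_2$. Let $N$ be spanned by the polynomial solutions of the relation $P\in S_1$.

By Proposition \ref{prop:smooth}, the jets of $\cK$, of $\cM$ and of sections of $N$ are bi-smooth. So is $\cJ^r$ for $Y=X$, since it is spanned by jets of sections of $N$ and by multiples of jets of elements of $\cM$ vanishing at the base point.

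\begin{lemma}\label{lem:type}
The pair $(\cK,N)$ has finite type along $X$.
\end{lemma}

\begin{proof}
It remains to prove \eqref{eq:type}. On a typical leaf, take the coordinates $x$ for $f$ and $y$ for $g$, and the frames, given by Proposition \ref{prop:normal}. We work in an open set where all of them are nondegenerate. By Lemma \ref{lem:zeroone}, a polynomial in $(x,y)$ either vanishes on the leaf or is nonzero almost everywhere. So the Zariski closure $Z$ of the image of $(x,y)$ is irreducible, and its proper subvarieties are null. The measurable functions on the leaf form a vector space over the function field $\R(Z)$.

Choose measurable linear maps $\ell$ and $\ell'$, with values in one Euclidean space, such that $\ker\ell=S_1$ and $\ell P=\ell'Q$ on $\mathcal S$. Expand their entries in a basis of their span over $\R(Z)$. This gives matrices $\hat\ell$ and $\hat\ell'$ of rational functions on $Z$, such that every polynomial solution satisfies
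\[
\chi_P:=\hat\ell(x,y)P(x)=\hat\ell'(x,y)Q(y)\quad\text{on }Z .
\]

Both projections of $Z$ are dominant. Choose rational vector fields spanning the tangent spaces to the fibers of each projection. Near almost every point $z$, the variety is smooth, the projections are submersions, and these fields generate an integrable distribution of constant rank. Let $O$ be its local leaf through $z$.

Elements of $\cM$ are first integrals of this distribution. Conversely, a local first integral is a smooth function of $x$ and also of $y$. By Lemma \ref{lem:approx}, it is constant along $X$. Thus $x(O)$ is a neighborhood of $z$ in $z+X$.

Next, $N(x)$ is the common kernel of the $\hat\ell(x,y)$ as $(x,y)$ runs over the local fiber of $x$. Indeed, near a generic point this common kernel is an analytic subbundle, cut out by $\hat\ell$ and finitely many of its derivatives along the fibers. It contains the polynomial solutions of $P\in S_1$. Its sections are local solutions of this relation, so they lie in $N$ by Lemma \ref{lem:approx}.

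We now propagate orders of vanishing, as in Nadel's argument for rational curves \cite{Na}. Let $\zeta$ be one of our fields. It kills either $x$ or $y$. So each entry of $\chi_P$ is a combination, with $\zeta$-constant coefficients, of a fixed finite set of rational functions. All these entries therefore satisfy one monic linear differential equation along $\zeta$. Its order $m_0$ and its rational coefficients do not depend on $P$. We may assume that the coefficients are regular at $z$.

The vector $(\zeta^i\chi_P)_{i<m_0}$, composed with the flow of $\zeta$, is a smooth matrix times the same vector. Hence flowing along $\zeta$ lowers the order of vanishing of $\chi_P|_O$ by at most $m_0$. By the Chow--Rashevskii theorem, a bounded number $k_0$ of such flows reach a neighborhood of $z$ in $O$.

Let $m>k_0m_0$, and suppose that $j^m_zP\in\cJ^m_z$. Then $\chi_P|_O$ has zero $m$-jet at $z$, so it vanishes near $z$. Since $O$ contains the local fibers of $x$, it follows that $P\in N$ near $z$ in $z+X$. This holds for a set of $z$ of positive measure, and so by ergodicity for almost every $z$, with one $m$. Recurrence, applied in each weight, extends the conclusion to all of $z+X$.
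\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:match}]
The kernel of $\cL$ is $\langle b_v,e_t\rangle$, where we lift $e_t$ to a $u$-parallel section of $B_2$ and $b_v$ to an $s$-parallel section of $S_1^\perp\subset N^\perp$. Then $e_t\in\cK$, and $b_v$ is $s$-polynomial of fixed weight. Choose finitely many $s$-polynomial sections $a_i$ spanning $\cR^m$ along $W^s(z)$, and write $j^me_t=\sum_ic_i(t)a_i$ there. Proposition \ref{prop:degree} gives
\[
\phi(z+v+t)=\sum_ic_i(t)p_{i,v}(t)\qquad(v\in X),
\]
where the $p_{i,v}$ are polynomials of bounded degree. By Lemma \ref{lem:rank}, $\cL$ is constant.
\end{proof}

\section{The linearization theorem}\label{sec:lin}

We assume the hypothesis of Theorem \ref{thm:lin}. We first find a conformal subbundle of $E^u$, and then a linear flow that is smooth along the unstable leaves of $f$.

\begin{lemma}\label{lem:single}
The bundle $E^u$ has a nonzero bi-smooth subbundle with a single exponent.
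\end{lemma}

\begin{proof}
Let $\cV$ be the tensor power and $S_2/S_1$ its constant top line. Identify this line with the trivial bundle carrying a constant multiplier. By the Hopf argument, $\{(P,c)\in S_2\oplus\R:[P]=c\}$ is an $s$-smooth relation over $f$ alone, and it has a solution with $c=1$. By Proposition \ref{prop:smooth}, the values of its solutions give bi-smooth bundles $N\subset H\subset\cV$ with $H/N\cong S_2/S_1$.

Let $\mathfrak g\subset\End(E^u)$ be the Lie algebra of the stabilizer of $H$ and $N$. It is algebraic and bi-smooth. It contains the endomorphism $\Gamma$ that multiplies each Oseledets space by its exponent. By the Levi decomposition \cite{Mo}, we have $\mathfrak g=\mathfrak l\ltimes\mathfrak u$, where $\mathfrak u$ is the unipotent radical and $\mathfrak l\ni\Gamma$ acts completely reducibly. Thus $H=N\oplus\R w$ for an $\mathfrak l$-invariant line $\R w$, which lies in the top eigenspace of $\Gamma$.

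Suppose that $Z\in\mathfrak l$ and $[\Gamma,Z]=-aZ$ with $a>0$. Then $Zw=0$. Let $e$ be the Pl\"ucker vector of the sum of the first few Oseledets spaces of $E^u$, in decreasing order of exponents. It spans the top eigenspace of one tensor factor of $\cV$. So $w=e\otimes w'$, and $Zw=0$ forces $Ze\in\R e$. Thus $Z$ preserves every such sum while lowering exponents, and $Z=0$. The eigenvalues of $\operatorname{ad}\Gamma$ on $\mathfrak l$ are symmetric about zero, so $\Gamma$ is central in $\mathfrak l$.

The bundle $\mathfrak u$ is the kernel of the trace form on $\mathfrak g$, so it is bi-smooth. Its common kernel $W_0\subset E^u$ is nonzero and bi-smooth. On $W_0$, the element $\Gamma$ commutes with $\mathfrak g$. Therefore the quotient $\mathfrak g|_{W_0}$ has the single exponent zero. By Proposition \ref{prop:ledrappier}, the line through $\Gamma|_{W_0}$ is bi-smooth. Since its trace is a nonzero constant, $\Gamma|_{W_0}$ is itself bi-smooth. Take any of its eigenspaces.
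\end{proof}

\begin{lemma}\label{lem:conformal}
After passing to a finite cover and an iterate, $E^u$ has a nonzero bi-smooth subbundle $W$ with an invariant conformal structure.
\end{lemma}

\begin{proof}
Apply Proposition \ref{prop:ledrappier} to the bundle of Lemma \ref{lem:single}. We must show that the resulting subspaces $W_j$ can be labelled consistently. High symmetric powers of their Pl\"ucker lines give independent lines $\cL_j$ in a tensor bundle $\cV$. Let $\mathcal A\subset\End\cV$ consist of the maps preserving each $\cL_j$, and let $N\subset\mathcal A$ consist of those killing each $\cL_j$. Both bundles are bi-smooth. Let $\cK$ be the smooth sections of $\mathcal A$ over an unstable leaf that act on each $\cL_j$ by a constant.

By Lemma \ref{lem:approx} and Proposition \ref{prop:smooth}, the $r$-jets of sections of $\mathcal A/N$ form a bi-smooth bundle of commutative algebras. The space $j^r\cK$ is the preimage of the span of its idempotents. These are finitely many nondegenerate solutions of $p^2=p$, so their span is bi-smooth by the implicit function theorem. Thus $(\cK,N)$ has finite type along $\E$, with $m=0$.

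Label the lines continuously along $W^s(z)$ and along $W^s(z+v)$. By Proposition \ref{prop:degree}, the permutation matrix of the unstable holonomy from $z+t$ to $z+v+t$ agrees almost everywhere with a smooth function of $t$. So it is constant. This gives a labelling over $\R^d$ that is parallel for both holonomies. The labels are permuted by $\Z^d$ and by $L$, so they are fixed by an invariant sublattice of finite index and by an iterate. Take $W=W_1$.
\end{proof}

Passing to a cover and an iterate does not affect the conclusion of Theorem \ref{thm:lin}, so we do this.

\begin{lemma}\label{lem:field}
There is a nonzero invariant subspace $Y\subset\E$ such that, on almost every unstable leaf, each translation flow in $Y$ is generated by a vector field that is polynomial for $f$ and has negative weight.
\end{lemma}

\begin{proof}
Let $W=W^{(1)}\subset W^{(2)}\subset\cdots\subset F$ be the bundles spanned by iterated brackets of sections of $W$. By Lemma \ref{lem:approx} and Proposition \ref{prop:smooth}, they are bi-smooth. By Proposition \ref{prop:foliation}, the leaves of $F$ are the cosets of an invariant subspace $Y$.

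The local leaf space of $F$ carries a smooth measure and the Lebesgue measure of $\E/Y$. They are equivalent, because the SRB measure is $\haar$. So the Jacobian of $f$ on $E^u/F$ is measurably cohomologous to that of $L$ on $\E/Y$. Hence its Jacobian on $F$ is cohomologous to $|\det L|_Y|$.

Each $W^{(i)}/W^{(i-1)}$ is an equivariant quotient of $W^{\otimes i}$. So this Jacobian is also cohomologous to the $Q$th power of the conformal factor on $W$, where $Q=\sum_ii\dim(W^{(i)}/W^{(i-1)})$. After rescaling, $W$ has a measurable metric $|\cdot|_*$ that $Df$ multiplies by a constant $e^\chi$, and
\begin{equation}\label{eq:det}
e^{Q\chi}=|\det L|_Y|,\qquad Q\ge\dim Y,\quad\text{with equality only if }W=F .
\end{equation}

By the Hopf argument, this metric is $u$-parallel and is preserved by $D\Hol_t$. It is smooth on one typical unstable leaf. Transporting from that leaf and using Lemma \ref{lem:sobolev}, we see that $\sup_{w\in W}|w|/|w|_*$ is $\haar$-integrable, where $|w|$ now denotes Riemannian length.

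Let $\eta:\R^d\to\mathbb C$ be linear, with $\eta\circ L=a\eta$ and $\eta|_Y\ne0$. Choose $\eta_0$, smooth for $f$, with $\eta_0-\eta$ periodic. Then $a^{-n}\eta_0\circ f^n\to\eta$ uniformly. The differentials along $W$ are $(e^\chi/a)^nU^n(d\eta_0|_W)$, where $U=e^{-\chi}f^*$ is an isometry on $L^1$ sections of $W^*\otimes\mathbb C$.

If $|a|>e^\chi$, these differentials tend to zero in $L^1$. Then $\eta$ is constant along curves tangent to $W$, and hence along $Y$, a contradiction. So all eigenvalues of $L|_Y$ have modulus at most $e^\chi$. By \eqref{eq:det}, they all have modulus exactly $e^\chi$, and $W=F$.

By the mean ergodic theorem, the Ces\`aro averages of the differentials now converge in $L^1$. Thus the invariant projection $\R^d\to Y$ has an equivariant distributional derivative $\beta:W\to Y$. By the Hopf argument, $\beta$ is $u$-parallel, hence smooth on almost every unstable leaf. It is injective, since the projection is injective on cosets of $Y$ and would be constant along any parallel field in $\ker\beta$. For $v\in Y$, the parallel field $\beta^{-1}v$ has weight $-\chi$ and generates translation in the direction $v$.
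\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:lin}]
Let $\cP^k_z$ be the space of polynomial functions of weight at most $k$. The fields of Lemma \ref{lem:field} map it into itself, and so do their flows. Therefore the finite dimensional space
\[
V_z=\{v\mapsto P(z+v):P\in\cP^k_z\}\subset C(\E)
\]
satisfies $V_{z+y}=V_z$ for $y\in Y$. By ergodicity, it is almost surely equal to one space $V$. Since $V_{z+v}$ is a translate of $V_z$, the space $V$ is invariant under all translations of $\E$.

A finite dimensional translation invariant space of continuous functions consists of smooth functions. For large $k$, the space $\cP^k_z$ contains local coordinates for $f$. These are thus smooth functions of the linear coordinates, and by Sard's theorem they are nondegenerate on a nonempty open set. Ergodicity and recurrence show that the two smooth structures agree on almost every unstable leaf.
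\end{proof}

\end{document}
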